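\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\eps}{\varepsilon}

\title[A finiteness theorem for four-manifolds]
{A finiteness theorem for four-manifolds\\ with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that closed four-manifolds with lower bounds on Ricci curvature and volume, and upper bounds on diameter and second Betti number, fall into finitely many homeomorphism types. We also prove that a complete four-manifold with nonnegative Ricci curvature, Euclidean volume growth and finite second Betti number is the interior of a compact topological manifold bounded by a spherical space form. By examples of Perelman and Menguy, neither statement holds without the assumption on the second Betti number.
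\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\mathcal{M}(v,D)$ be the class of closed connected Riemannian $4$-manifolds with
$$
\Ric \geq -3,\qquad \Vol \geq v > 0,\qquad {\rm diam} \leq D.
$$
It is a basic problem to decide how much of the topology these bounds control. They allow only finitely many fundamental groups \cite{An}. The corresponding class in dimension three contains finitely many homotopy types \cite{Zhu}, and in fact finitely many diffeomorphism types \cite{Si}. If the lower bound is imposed on the sectional curvature, there are finitely many homeomorphism types \cite{GPW}. For a two-sided Ricci bound one has the following.

\begin{thm}[Anderson--Cheeger \cite{AC}, Cheeger--Naber \cite{CN}]\label{ACN}
The members of $\mathcal{M}(v,D)$ with $\Ric \leq 3$ fall into finitely many diffeomorphism types.
\end{thm}

Anderson and Cheeger proved this under a bound on the second Betti number $b_2$, which Cheeger and Naber showed to be automatic. Without the upper Ricci bound the theorem is false, since Perelman \cite{Pe} constructed noncollapsed $4$-manifolds with $\Ric \geq 3$ and arbitrarily large $b_2$. Similarly, Menguy \cite{Me} found complete $4$-manifolds with $\Ric > 0$, Euclidean volume growth and $b_2 = \infty$. To our knowledge it has remained open, even for homotopy types, whether the growth of $b_2$ is the only way in which finiteness can fail. Our main result says that it is.

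\begin{thm}\label{Main1}
For all $v$, $D$ and $b$, the members $M$ of $\mathcal{M}(v,D)$ with $b_2(M) \leq b$ fall into finitely many homeomorphism types.
\end{thm}

The counterpart for open manifolds describes the end completely.

\begin{thm}\label{Main2}
Let $M$ be a complete $4$-manifold with $\Ric \geq 0$ and Euclidean volume growth. If $b_2(M) < \infty$, then $M$ is homeomorphic to the interior of a compact topological $4$-manifold. The boundary of the latter is a spherical space form $S^3/\Gamma$, homeomorphic to the cross-section of every tangent cone of $M$ at infinity.
\end{thm}

For an open subset $U$ of a $4$-manifold, let $e(U)$ be the rank of the rational intersection form on the preimage of $U$ in the orientation double cover. When $U$ is orientable, $e(U) = 0$ means that any two $2$-cycles in $U$ have intersection number zero. Both theorems rest on the following regularity statement.

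\begin{prop}\label{MainProp}
Let $(M_i, x_i)$ be complete pointed $4$-manifolds with $\Ric \geq -3$ and $\Vol\,B(x_i,1) \geq v > 0$, converging to $(X,x)$ in the pointed Gromov--Hausdorff sense. Assume that
\begin{itemize}
\item[(1)] some tangent cone $C(Z)$ of $X$ at $x$ has $H_1(Z;\Z) = 0$;
\item[(2)] there is $\eps > 0$ with $e(B(x_i,\eps)) = 0$ for all large $i$.
\end{itemize}
Then there are $C, r_0 > 0$ such that, for all large $i$, all $y \in B(x_i,r_0)$ and all $r \leq r_0$, the ball $B(y,r)$ is contractible in $B(y,Cr)$.
\end{prop}

\noindent {\bf Remark:} The closest earlier work is that of Bru\`e, Pigati and Semola \cite{BPS}, on which we rely. They show that the cross-sections of the limit cones are spherical space forms. Our concern is the topology of the manifolds themselves, which the cones alone do not determine; related questions are collected in \cite[\S 5]{Se}. Fundamental groups in this setting are studied in \cite{HH}, and restrictions on manifolds already assumed to have finite topological type are given in \cite{CMS}. Semola's conjecture that a contractible manifold as in Theorem \ref{Main2} is homeomorphic to $\R^4$ is the subject of the recent paper of An and Yoon \cite{AY}, and we do not treat it here. For orientable manifolds with finite fundamental group, Theorem \ref{Main1} already follows from \cite{An} and \cite{HK}.

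\vspace{2mm}

The idea behind Proposition \ref{MainProp} comes from the gap theorem of Akutagawa, Endo and Seshadri \cite{AES}. They observe that a bubble in a sequence of Einstein metrics on $S^4$ produces a spherical space form which separates a homologically trivial manifold. An embedding obstruction \cite{CH} then excludes almost all space forms, and an analytic argument excludes the remaining one. We follow the same two steps, with $e$ in place of their curvature energy. Under a lower Ricci bound there is no smooth convergence, so we have neither an embedded space form nor an eta invariant. Instead, a version of Hantzsche's linking argument \cite{Ha} shows that a bubble whose cross-section has $H_1 \neq 0$ creates a nontrivial covering of its complement. A gradient estimate shows that no such covering exists.

In \S 2 we deduce Theorems \ref{Main1} and \ref{Main2} from Proposition \ref{MainProp}. In \S 3 we establish two key results on sequences converging to a cone, and in \S 4 we use them to prove the proposition.

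\section{Preliminaries and proofs of Theorems 1.2 and 1.3}

An orthogonal sum of nondegenerate subspaces is nondegenerate. Hence
\begin{equation}\label{super}
e(U) \geq e(U_1) + \dots + e(U_k)\quad \text{for disjoint open sets } U_1, \dots, U_k \subset U.
\end{equation}

A sequence $(M_i,p_i)$ of complete pointed $4$-manifolds is called {\it noncollapsed} if $\Ric \geq -3$, $\Vol\,B(p_i,1) \geq v > 0$, and it converges to a pointed space $X$. It is called {\it conical} if, in addition, $\Ric \geq -\delta_i$ with $\delta_i \to 0$, and $X$ is a metric cone $C(Z)$ whose vertex $o$ is the base point. We write $|z|$ for the distance to $o$. We fix Gromov--Hausdorff approximations $f_i : M_i \to X$, and say that $y$ lies {\it over} $K \subset X$ if $f_i(y) \in K$.

We use the following facts of Cheeger and Colding \cite{CC1}, \cite{CC2}, all of which are local. Volumes converge. A ball whose Bishop--Gromov ratio is almost constant over a long range of scales is close to a cone. Near a regular point of $X$, the approximations can be replaced by homeomorphisms. Since the Bishop--Gromov ratio is monotone and bounded, any sequence of longer and longer ranges of small scales contains scales at which a subsequence becomes conical.

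By \cite{BBP}, noncollapsed $4$-manifolds with $\Ric \geq -3$ are uniformly locally orientable, and those in Theorem \ref{Main2} are orientable. In particular, in a conical sequence each ball $B(p_i,R)$ is orientable for large $i$.

\begin{thm}[{Bru\`e--Pigati--Semola \cite[Theorems 1.4, 1.6, 1.11, Remark 1.12]{BPS}}]\label{BPSthm}
$(1)$ If $C(Z)$ is the limit of a conical sequence, then $Z$ is a noncollapsed ${\rm RCD}(2,3)$ space homeomorphic to a spherical space form. At each point of $C(Z) - \{o\}$, the tangent cones have cross-section homeomorphic to $S^3$.

$(2)$ Let $Z_k \to Z$ be compact noncollapsed ${\rm RCD}(2,3)$ spaces, all of them topological manifolds. Then, for large $k$, the Gromov--Hausdorff approximations are uniformly $o(1)$-close to homeomorphisms.
\end{thm}

Call a point $x$ in the limit of a noncollapsed sequence {\it good} if the conclusion of Proposition \ref{MainProp} holds for points $x_i \to x$, and {\it bad} otherwise. The good points form an open set.

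\begin{thm}[Grove--Petersen--Wu \cite{GPW}]\label{GPWthm}
Let $U \subset X$ be an open set of good points, $K \subset U$ a compact set and $\eps > 0$. For all large $i$ and $j$ there is a homeomorphism $h$ from an open subset of $M_i$ onto an open subset of $M_j$, both containing all points over $K$, with $d(f_j \circ h, f_i) < \eps$. If $U$ is a topological manifold, the same holds with $U$ in place of $M_i$.
\end{thm}

The theorem is stated in \cite{GPW} for closed manifolds. We recall the proof, since each of its steps is local.

\begin{proof}
The space $U$ is finite dimensional and inherits local contractibility, so it is an ANR. It is a homology $4$-manifold, and the $f_i$ may be chosen to be homotopy equivalences with control $o(1)$ over each compact subset \cite{GPW}, \cite{Pet}. The product $U \times \R^2$ has the disjoint disks property \cite{Da}. Each of its components contains manifold points, so it has a resolution \cite{Q3}. By Edwards' theorem \cite{Da} it is a manifold.

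Apply the $\alpha$-approximation theorem \cite{CF}, in its local form \cite{Ch}, to the maps $f_i \times {\rm id}$. Over any given compact subset of $U \times \R^2$, we obtain a homeomorphism from $M_i \times \R^2$ to $M_j \times \R^2$ with control $o(1)$. The region between $M_j \times \R \times \{0\}$ and the image of $M_i \times \R \times \{1\}$ is an $h$-cobordism with control $o(1)$ over a compact subset of $U \times \R$, and its local fundamental groups are trivial. Quinn's thin $h$-cobordism theorem \cite{Q1} gives a controlled homeomorphism from $M_i \times \R$ to $M_j \times \R$ there. Repeating this step with the five-dimensional theorem \cite{Q2}, \cite[\S 7.2]{FQ} gives $h$.
\end{proof}

\begin{defi}
Fix $v > 0$, and let $M$ be complete, $p \in M$ and $r > 0$. In this definition $M$ is rescaled so that $r$ becomes $1$.

$(1)$ The pair $(p,r)$ is a {\it $\delta$-neck} if $\Ric \geq -\delta$, $\Vol\,B(p,1) \geq v$, the pointed ball $B(p,1/\delta)$ is $\delta$-close to a ball about the vertex of a cone, and
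$$
e(\{\delta < d(p,\cdot) < 1/\delta\}) = 0.
$$

$(2)$ An {\it $\eps$-chart} at $(p,r)$ is an open topological embedding $\phi$ of $\{1/10 < |z| < 10\} \subset C(Z)$ into $M$ which, extended by $o \mapsto p$, changes distances by less than $\eps$. Here $Z$ is any noncollapsed ${\rm RCD}(2,3)$ space homeomorphic to a spherical space form. The set $\phi(\{|z| = 1\})$ is an {\it $\eps$-section}.
\end{defi}

For small $\eps$ and $\delta$, the image of an $\eps$-chart on a $\delta$-neck contains $\{r/5 \leq d(p,\cdot) \leq 9r\}$, by connectedness. Thus an $\eps$-section bounds a compact topological submanifold containing $B(p,r/2)$.

We assume Proposition \ref{MainProp} for the rest of this section.

\begin{lemm}\label{Neck}
There are positive constants $\delta_0, \eps_0, C_0, r_0$, depending only on $v$, with the following properties.

$(1)$ If $(p,r)$ is a $\delta_0$-neck, $r/20 \leq d(p,y) \leq 20r$ and $s \leq r_0r$, then $B(y,s)$ is contractible in $B(y,C_0s)$.

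$(2)$ For each $\eps > 0$ there is $\delta(\eps) > 0$ such that every $\delta(\eps)$-neck carries an $\eps$-chart.

$(3)$ If $(p,r)$ is a $\delta_0$-neck and $2r \leq r' \leq 4r$, then the region between any $\eps_0$-section at $(p,r)$ and any $\eps_0$-section at $(p,r')$ is a topological product.
\end{lemm}

\begin{proof}
In each case we take counterexamples with $r = 1$ and $\delta \to 0$. A subsequence is conical, with limit $C(Z)$.

(1) The centres $y$ subconverge to a point of $C(Z) - \{o\}$. By Theorem \ref{BPSthm}(1), Proposition \ref{MainProp} applies at this point, which is a contradiction.

(2) By (1), the manifold $\{1/15 < |z| < 15\}$ consists of good points. Theorem \ref{GPWthm} gives $\eps$-charts modelled on $Z$.

(3) Here we also let $\eps_0 \to 0$. The cross-sections used in the two charts then converge to $Z$. By Theorem \ref{BPSthm}(2) we may reparametrize both charts by annuli in $C(Z) - \{o\} = Z \times (0,\infty)$, so that they are $o(1)$-close to inverses of $f_i$. The transition map $\psi$ then converges uniformly to the identity on $Z \times [1,6]$. By the Edwards--Kirby theorem \cite{EK}, it eventually agrees on $Z \times [2,4]$ with a homeomorphism supported in $Z \times (3/2,5)$. This homeomorphism carries $Z \times [1,r']$ onto the region between $Z \times \{1\}$ and $\psi(Z \times \{r'\})$.
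\end{proof}

Put $\delta_1 = \min\{\delta_0, \delta(\eps_0/2)\}$. Inserting intermediate sections, we obtain:
\begin{itemize}
\item[$(*)$] If $r' \geq 2r$ and $(p,s)$ is a $\delta_1$-neck for all $s \in [r,r']$, then the region between any $\eps_0$-sections at $(p,r)$ and at $(p,r')$ is a topological product.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Main2}]
Since $M$ is orientable, $e(M) \leq 2b_2(M) < \infty$. So $e(M) = e(B(p,R))$ for some $R$, and by (\ref{super}) the complement of the closed ball has $e = 0$. Every tangent cone at infinity is a metric cone. Hence $(p,r)$ is a $\delta_1$-neck for all large $r$.

Choose $\eps_0$-sections at $(p,2^j)$ for all large $j$, and let $W$ be the compact manifold bounded by the first. By $(*)$, $M$ is homeomorphic to $W \cup (\partial W \times [0,\infty))$, and so to the interior of $W$. If $C(Z)$ is a tangent cone at infinity, the proof of Lemma \ref{Neck}(2) gives $\eps_0$-sections homeomorphic to $Z$ at arbitrarily large scales. By $(*)$ they are homeomorphic to $\partial W$.
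\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Suppose that $M_i \in \mathcal{M}(v,D)$ are pairwise non-homeomorphic and $b_2(M_i) \leq b$. The numbers $e(M_i)$ are bounded. This is clear if $M_i$ is orientable. Otherwise the orientation cover $\widehat M_i$ satisfies
$$
b_2(\widehat M_i) = 2\chi(M_i) - 2 + 2b_1(\widehat M_i),
$$
where $\chi(M_i) \leq 1 + b$, and $b_1(\widehat M_i)$ is bounded in terms of $D$ by Gromov's estimate. We decompose $M_i$ along a bubble tree, in the manner of \cite{AC} and \cite{CN}.

After decreasing $v$, all balls of radius $r \leq 1$ have volume at least $vr^4$. Let $V(y,r)$ be the Bishop--Gromov ratio relative to hyperbolic space. We always compute it in the original metric, even when radii are measured in a rescaled one. Fix $L \geq 1/\delta_1$ and $\eta > 0$ such that, for small $r$, the inequality $V(y,r/L) - V(y,Lr) \leq 2\eta$ implies all the conditions for a $\delta_1$-neck except the one on $e$. Take $\eta$ so small that a point of volume density at least $1 - 2\eta$ has cross-sections homeomorphic to $S^3$.

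\smallskip
{\it Step 1: Bad points are isolated.} Let $X$ be a limit of the $M_i$, or of pointed blow-ups of them. Pass to a subsequence along which $e$ is eventually constant on the balls of rational radius about sequences converging to the points of a countable dense subset of $X$. Then for every $x \in X$ there is an integer $m(x)$ such that, for $x_i \to x$ and each sufficiently small $r$,
$$
e(B(x_i,r)) = m(x) \quad \text{for all large } i.
$$
Let $\theta(x)$ be the volume density at $x$. By (\ref{super}), for each sufficiently small $r$ the pair $(x_i,r)$ is a $\delta_1$-neck for large $i$. By Lemma \ref{Neck}(1), a punctured neighbourhood of $x$ consists of good points. So the bad points form a closed discrete set. By Proposition \ref{MainProp}, a bad point has $m(x) > 0$ or $\theta(x) < 1 - 2\eta$.

\smallskip
{\it Step 2: Blowing up a bad point.} Let $x$ be bad, and write $m = m(x)$ and $\theta = \theta(x)$. Define
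$$
t_i(y) = \inf\{\, r > 0 \mid e(B(y,r)) \geq m \ \text{ and }\ V(y,r) \leq \theta + \eta \,\}.
$$
Both conditions persist as $r$ increases. We have $t_i(x_i) \to 0$. For fixed $i$ the function $t_i$ has a positive lower bound, because very small balls have $e = 0$ and $V > 1 - \eta$.

Choose $N_i \to \infty$ with $N_it_i(x_i) \to 0$. Starting at $x_i$, repeatedly replace the current point $y$ by a point $y' \in B(y,N_it_i(y))$ with $t_i(y') < t_i(y)/2$, as long as one exists. The process stops at a point $y_i$, and $y_i \to x$. Put $\tau_i = t_i(y_i)$. Then $\tau_i \to 0$ and
\begin{equation}\label{pick}
t_i \geq \tau_i/2 \quad \text{on } B(y_i,N_i\tau_i).
\end{equation}
Fix a small $\rho > 0$ such that $V(y_i,\rho) \geq \theta - \eta$ and $e(B(y_i,\rho)) = m$ for large $i$. By monotonicity and (\ref{super}),
\begin{equation}\label{long}
(y_i,r) \text{ is a $\delta_1$-neck for all } r \in [2L\tau_i, \rho/L].
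\end{equation}

Let $X'$ be a subsequential limit of $(M_i,y_i)$ rescaled by $\tau_i^{-1}$. By (\ref{long}) and Lemma \ref{Neck}(1), its bad points lie in a bounded set. By Step 1 there are finitely many. Each $x' \in X'$ has $m(x') \leq m$ and $\theta(x') \geq \theta$, by monotonicity. We cannot have both $m(x') = m$ and $\theta(x') < \theta + \eta$, since then $t_i(x'_i) = o(\tau_i)$ for $x'_i \to x'$, contrary to (\ref{pick}). Thus the nonnegative quantity
$$
m + (1 - \theta)/\eta
$$
drops by at least $1$ on passing from $x$ to $x'$.

Start with a compact limit of the $M_i$, and apply this construction to every bad point repeatedly. After finitely many passages to subsequences we obtain a finite tree of limits $X^a$.

\smallskip
{\it Step 3: Assembling $M_i$.} Consider one limit $X^a$, with its own scaling. For each of its bad points $x$, fix a small scale $r_x \leq \rho/L$, so that the balls $B(x,20r_x)$ are disjoint. If $X^a$ is not the root, also fix a scale $R \geq 2L$ so large that these balls lie within distance $R/20$ of the base point. Choose $(\eps_0/2)$-sections in $M_i$ at the pairs $(y_i,r_x)$, and at scale $R$ about the base point. They bound a compact manifold $W^a_i$. This manifold and the images of the charts lie over a fixed compact set of good points.

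By Theorem \ref{GPWthm} there is $i_0$ such that, for $i \geq i_0$, a neighbourhood of this part of $M_{i_0}$ is carried into $M_i$ by a homeomorphism which takes our $(\eps_0/2)$-charts to $\eps_0$-charts. Replace $W^a_i$ by the image of $W^a_{i_0}$. It is again the region bounded by the corresponding sections, and its homeomorphism type no longer depends on $i$.

By (\ref{long}) and $(*)$, for large $i$ the rest of $M_i$ is a disjoint union of products joining the boundary components of the $W^a_i$ in pairs. So $M_i$ is obtained from a fixed finite collection of compact manifolds by gluing along homeomorphisms of spherical space forms. These homeomorphisms fall into finitely many isotopy classes \cite{Mc}. Hence infinitely many of the $M_i$ are homeomorphic, a contradiction.
\end{proof}

\section{Two key results on conical sequences}

Throughout this section $(M_i,p_i)$ is a conical sequence with limit $C(Z)$. We put $\Gamma = \pi_1(Z)$ and $d_i = d(p_i,\cdot)$. Since $Z$ is connected, for fixed $0 < a < b$ and $\kappa > 0$ the set $\{a + \kappa \leq d_i < b\}$ lies in a single component of $\{a < d_i < b\}$ when $i$ is large. We denote this component by $A_i(a,b)$.

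Since $C(Z) - \{o\}$ is a manifold, we may take $f_i$ continuous on each fixed annulus. A continuous approximation into a manifold part of a noncollapsed limit has degree $\pm 1$. Indeed, the degree can be computed near a regular point, where the map is uniformly close to a homeomorphism.

\subsection{Fundamental groups of annuli}

The two lemmas below are close to arguments in \cite{BPS} and \cite{HH}, and we claim no novelty for them. We prove them in the form we need.

\begin{lemm}\label{Small}
Let $0 < a < b$ and $0 < \eps < a/2$. There is $\delta > 0$ such that, for large $i$ and $a \leq d_i(y) \leq b$, every loop in $B(y,\delta)$ is null-homotopic in $B(y,\eps)$.
\end{lemm}

\begin{proof}
Otherwise, along a subsequence, there are points $y_i$ and radii $\mu_i \to 0$ for which the image $H_i$ of $\pi_1(B(y_i,\mu_i))$ in $\pi_1(B(y_i,\eps))$ is nontrivial. Let $(\widetilde B_i,\tilde y_i)$ be the universal cover of $B(y_i,\eps)$.

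The group $H_i$ is generated by elements moving $\tilde y_i$ by at most $3\mu_i$. We bound its order by Anderson's argument \cite{An}. If $|H_i| \geq N$, then $H_i$ has $N$ distinct elements of word length at most $N$. Translating a fundamental domain by them gives, for large $i$,
$$
N\,\Vol\,B(y_i,\eps/8) \leq \Vol\,B(\tilde y_i,\eps/4).
$$
So $|H_i|$ is bounded. We may therefore choose $h_i \in H_i$ of a fixed prime order $q$, moving $\tilde y_i$ by $O(\mu_i)$.

The points $y_i$ subconverge to an interior point of a ray. Hence there are points $y'_i$ with $d_i(y'_i) - d_i(y_i)$ bounded away from zero and
$$
\mu'_i := d_i(y_i) + d(y_i,y'_i) - d_i(y'_i) \to 0.
$$
Choose $s_i \to 0$ with $(\mu_i + \mu'_i)/s_i \to 0$, such that $(\widetilde B_i,\tilde y_i)$ rescaled by $s_i^{-1}$ subconverges to a cone $T$ based at its vertex. The $h_i$ subconverge to an isometry $h$ of $T$ fixing the vertex, with $h^q = {\rm id}$.

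The lifts of the functions $(d_i - d_i(y_i))/s_i$ subconverge to an $h$-invariant $1$-Lipschitz function $\beta$. The lifts of minimal geodesics from $y_i$ to $p_i$ and to $y'_i$ subconverge to a line along which $\beta$ has slope $1$. By the splitting theorem, $T = \R \times C(Y)$ with $\beta$ the first coordinate, and $h$ is induced by an isometry of $Y$.

The space $Y$ is an Alexandrov surface of curvature at least $1$ \cite{LS}, without boundary \cite{CC2}. It is not $\R P^2$, since an orientation-reversing loop through regular points would give one in $\widetilde B_i$. So $Y$ is a $2$-sphere. A periodic homeomorphism of $S^2$ is conjugate to an orthogonal map, by Ker\'ekj\'art\'o's theorem. We may thus identify $T$ with $\R^4$ so that $h$ is linear.

Choose smooth approximations into $\R^4$, defined on $h_i$-invariant neighbourhoods of $\tilde y_i$, and average them over $\Z_q$. The resulting maps are equivariant. They are still approximations, so they have degree $\pm 1$ over a ball about $0$. Since $h_i$ acts freely, an equivariant perturbation makes $0$ a regular value. The preimage of $0$ consists of free orbits. For $q = 2$ the degree is therefore even. For odd $q$ both actions preserve orientation, and each orbit contributes $\pm q$. In either case we have a contradiction.
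\end{proof}

\begin{lemm}\label{Ann}
Let $0 < a' < a < b < b'$. For large $i$, the map $f_i$ induces a surjection $\pi_1(A_i(a,b)) \to \Gamma$ whose kernel maps trivially to $\pi_1(A_i(a',b'))$. Moreover, given $\rho > 0$, for large $i$ and any point $y$ with $d_i(y) = \rho$, the group $\Gamma$ is generated by the images of loops at $y$ which lie in $A_i(\rho/2,2\rho)$ and have length at most $8\rho$.
\end{lemm}

\begin{proof}
As ${\rm diam}\,Z \leq \pi$, the group $\Gamma$ is generated by loops of length less than $7$ at any point. Approximating such loops by broken geodesics in $M_i$ gives the surjectivity and the last assertion.

Let $\gamma$ be a loop in $A_i(a,b)$ with $f_i \circ \gamma$ null-homotopic. By radial retraction, the null-homotopy can be taken in $\{a - o(1) \leq |z| \leq b + o(1)\}$. Triangulate the disk finely. Send the boundary vertices to $\gamma$ and the other vertices to points of $M_i$ approximating their images, and send the edges to minimal geodesics. By Lemma \ref{Small}, all triangles can be filled in $A_i(a',b')$, and $\gamma$ is homotopic there to the boundary polygon.
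\end{proof}

In particular, any covering of $A_i(a',b')$ restricts on $A_i(a,b)$ to the pull-back of a covering of $Z$.

\subsection{Coverings of a ball with a small hole}

A complete manifold with $\Ric \geq 0$ and Euclidean volume growth has only one end. The next lemma is a local form of this fact which tolerates a small hole. It adapts the classical argument using a bounded harmonic function and Bochner's formula.

\begin{lemm}\label{Cover}
Let $s_i \geq 0$ and $s_i \to 0$. Put $O_i = \{s_i < d_i < 3\}$ if $s_i > 0$, and $O_i = B(p_i,3)$ if $s_i = 0$. Let $\widehat O_i \to O_i$ be a finite covering with a section $\sigma$ which, for each fixed $t > 0$, is defined over $A_i(t,3)$ when $i$ is large.

Then there are a constant $C$ and a sequence $\eps_i \to 0$ with the following property for large $i$. If $c$ is a loop in $\{3s_i \leq d_i \leq 3/2\}$, based at a point $y$ with $d_i(y) = 3/2$, and
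$$
\int_c \big( \eps_i + Cs_i d_i^{-2} \big) < \frac12,
$$
then the lift of $c$ starting at $\sigma(y)$ is closed. No bound on the degree of the covering is required.
\end{lemm}

\begin{proof}
Choose $t_i \to 0$ with $t_i \geq 2s_i$, so slowly that $\sigma$ is defined over $\{t_i \leq d_i \leq 5/2\}$. The first Dirichlet eigenvalue of $B(p_i,5)$ is bounded away from zero. So for large $i$ the operator $-\Delta - \delta_i$ has a positive Dirichlet Green's function on this ball. Let $G$ have its pole at $p_i$, and let $G'$ have its pole at distance $4$ from $p_i$. The Gaussian heat kernel bounds \cite{SC} and noncollapsing give
$$
C^{-1}d_i^{-2} \leq G \leq Cd_i^{-2},\qquad C^{-1} \leq G' \leq C \qquad \text{on } B(p_i,3).
$$
We lift $d_i$, $G$ and $G'$ to $\widehat O_i$.

Take a smooth compact domain $\Omega \subset O_i \cap B(p_i,5/2)$ containing $\{2s_i \leq d_i \leq 2\}$. Let $u$ be the harmonic function on its preimage which equals $1$ on the $\sigma$-lift of $\partial\Omega \cap \{d_i \geq 2\}$ and $0$ on the rest of the boundary. Then $0 \leq u \leq 1$.

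Over $\Omega \cap \{d_i \geq t_i\}$, let $\mathbf{1}_\sigma$ be the indicator function of the image of $\sigma$. The function $u - \mathbf{1}_\sigma$ is harmonic, is bounded by $1$, and vanishes on the outer boundary. Since $G$ is superharmonic, the maximum principle gives
\begin{equation}\label{sheet}
|u - \mathbf{1}_\sigma| \leq Ct_i^2\,G .
\end{equation}
By the Cheng--Yau gradient estimate, $|\nabla u| \leq Ct_i^2$ on $\{d_i = 3/2\}$. If $s_i > 0$, the same estimate gives $|\nabla u| \leq C/s_i$ on $\{d_i = 3s_i\}$.

Bochner's formula shows that $(\Delta + \delta_i)|\nabla u| \geq 0$ weakly. The operator $\Delta + \delta_i$ obeys the maximum principle here, because it has the positive solution $G'$. Comparing $|\nabla u|$ with $Ct_i^2G' + Cs_iG$, we get
$$
|\nabla u| \leq Ct_i^2 + Cs_id_i^{-2} \qquad \text{on } \{3s_i \leq d_i \leq 3/2\}.
$$
Put $\eps_i = Ct_i^2$. Then $u$ changes by less than $1/2$ along the lift of $c$. By (\ref{sheet}), $u = 1 - o(1)$ at $\sigma(y)$, and $u = o(1)$ at all other points over $y$. Hence the lift is closed.
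\end{proof}

\section{Proof of Proposition 1.4}

We keep the notation of \S 3. Homology has integer coefficients unless stated otherwise. The first lemma excludes bubbles whose cross-section is not a homology sphere.

\begin{lemm}\label{Link}
Let $(M_i,p_i)$ be conical with limit $C(Z)$, where $H_1(Z) = 0$, and suppose that $e(B(p_i,4)) = 0$. Let $s_i \to 0$, and suppose that $(M_i,p_i)$ rescaled by $s_i^{-1}$ is conical with limit $C(Z')$. Then $H_1(Z') = 0$.
\end{lemm}

\begin{proof}
Write $A'_i(a,b)$ for the annuli of the rescaled sequence, and put $\Gamma' = \pi_1(Z')$ and $n = |\Gamma'|$. Put
$$
O_i(a) = \{as_i < d_i < 4\}.
$$
Suppose that there is a surjection $\Gamma' \to \Z_q$ with $q$ prime. It pulls back to a class $\chi \in H^1(\,\cdot\,;\Z_q)$ on $\{s_i/4 \leq d_i \leq 8s_i\}$.

\smallskip
{\it The topological step.} By Lemma \ref{Ann}, there are a loop $\gamma'$ in $A'_i(1,2)$ with $\chi(\gamma') \neq 0$ and a $2$-chain $c'$ in $A'_i(1/2,3)$ with $\partial c' = n\gamma'$. Let $S \subset A'_i(5,6)$ be the boundary of a smooth compact domain lying between the balls of radii $5.4\,s_i$ and $5.6\,s_i$. Represent the Poincar\'e dual of $\chi|_S$ by an integral $2$-chain $c$ in $S$. Then $\partial c = q\gamma$ for a $1$-cycle $\gamma$ in $S$.

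We claim that $\gamma' \neq 0$ in $H_1(O_i(1/2))$ or $\gamma \neq 0$ in $H_1(O_i(4))$. If not, write $\gamma' = \partial\Phi'$ in $O_i(1/2)$ and $\gamma = \partial\Phi$ in $O_i(4)$. Consider the integral $2$-cycles
$$
z = c - q\Phi, \qquad z' = n\Phi' - c' .
$$
The cycle $z$ lies in $O_i(4)$, so it is disjoint from $c'$ and $\gamma'$. Hence $z \cdot z' = n\,(z \cdot \Phi')$. Put $\Phi'$ in general position with respect to $S$. The part of $\Phi'$ inside $S$ is a homology between $\gamma'$ and $\Phi' \cap S$, and it lies in the domain of $\chi$. Therefore
$$
z \cdot \Phi' \equiv c \cdot \Phi' \equiv \pm\chi(\Phi' \cap S) \equiv \pm\chi(\gamma') \not\equiv 0 \pmod q .
$$
Thus $z \cdot z' \neq 0$, contradicting $e(B(p_i,4)) = 0$. This proves the claim.

Pass to a subsequence on which the same alternative holds, and let $a = 1/2$ or $a = 4$ accordingly. There is a homomorphism $\psi : H_1(O_i(a)) \to \Q/\Z$ which is nonzero on the cycle in question. On the relatively compact subset $\{(a + 1/10)s_i < d_i < 7/2\}$ it has finite image, and so it defines a finite cyclic covering of that set.

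\smallskip
{\it The analytic step.} For fixed $t > 0$ and large $i$, Lemma \ref{Ann} shows that $\psi$ factors through $\Gamma$ on $A_i(t,3)$. Since $H_1(Z) = 0$, the covering is trivial there. So Lemma \ref{Cover} applies, with $5s_i$ in place of $s_i$.

Fix $K \geq 30$. For large $i$, Lemma \ref{Ann} also shows that $\psi$ factors through a nonzero character of $\Gamma'$ on $A'_i(a + 1/5,2K)$. Take a minimal geodesic from $p_i$ to a point $y$ with $d_i(y) = 3/2$. At its point at distance $Ks_i$ from $p_i$, there is a loop in $A'_i(K/2,2K)$ of length at most $8Ks_i$ on which $\psi \neq 0$. Join this loop to $y$ along the geodesic. The resulting loop $\ell$ has no closed lift, while
$$
\int_\ell \big( \eps_i + 5Cs_id_i^{-2} \big) \leq 4\eps_i + \frac{C'}{K},
$$
with $C'$ independent of $K$. For $K$ large and then $i$ large, this contradicts Lemma \ref{Cover}.
\end{proof}

The second lemma shows that the remaining bubbles carry no topology.

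\begin{lemm}\label{Contract}
There is an absolute constant $R_0$ with the following property. Let $(M_i,p_i)$ be conical with limit $C(Z)$, where $H_1(Z) = 0$. Suppose that, for each $R$, we have $e(B(p_i,R)) = 0$ for large $i$. Then $B(p_i,1)$ is contractible in $B(p_i,R_0)$ for large $i$.
\end{lemm}

\begin{proof}
Write $B_R = B(p_i,R)$.

\smallskip
{\it The fundamental group.} Let $H$ be the image of $\pi_1(B_4)$ in $\pi_1(B_5)$. It is generated by loops made of two minimal geodesics from $p_i$ and an arbitrarily short arc joining their endpoints. Geodesics from the vertex of a cone are determined by their endpoints, so these two geodesics are uniformly $o(1)$-close. By Lemma \ref{Small}, their parts outside any fixed small ball about $p_i$ can be cancelled. Hence $H$ is generated by loops of length $o(1)$. It is finite, by the volume argument in the proof of Lemma \ref{Small}.

By Lemma \ref{Ann}, the associated $H$-covering of $B_4$ is given on the annuli $A_i(t,3)$ by a homomorphism $\alpha : \Gamma \to H$. The covering with fibre $H/\alpha(\Gamma)$ has a section over these annuli. Apply Lemma \ref{Cover}, with $s_i = 0$, to the short generators of $H$ joined to $\{d_i = 3/2\}$ by a fixed minimal geodesic. It shows that they all lie in $\alpha(\Gamma)$. So $\alpha$ is onto.

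A perfect spherical space form group is either trivial or the binary icosahedral group $I^*$. Thus, if $H \neq 1$, then $\Gamma = I^*$ and $H$ is $I^*$ or $A_5$. The fundamental class of $Z$ generates $H_3(I^*) = \Z_{120}$. Its image in $H_3(H)$ is nonzero, since $\ker\alpha$ has order at most $2$ and so $\alpha_*$ is an isomorphism on $5$-torsion.

Now let $S \subset A_i(1,2)$ bound a smooth compact domain lying between $B_{1.4}$ and $B_{1.6}$. Since $f_i$ has degree $\pm 1$, the class of $S$ in $H_3(H)$ is $\pm\alpha_*[Z] \neq 0$. But the covering extends over the domain, so this class is zero. Hence $H = 1$. By scaling, $\pi_1(B_R) \to \pi_1(B_{5R})$ is trivial for each fixed $R$ and large $i$.

\smallskip
{\it Homology.} Let $W$ be a smooth compact domain with $B_3 \subset W \subset B_4$. Let $z$ be a $k$-cycle in $B_1$, where $k = 2$ or $3$, and suppose that $z \neq 0$ in $H_k(W)$. By duality there are an integer $n$ and a relative $(4-k)$-cycle $c$ in $(W,\partial W)$, with coefficients in $\Z_n$, such that $z \cdot c \not\equiv 0 \pmod n$.

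The cycle $\partial c$ bounds mod $n$ in $A_i(2,5)$. For $k = 3$ this holds because the annulus is connected. For $k = 2$ it follows from Lemma \ref{Ann} and $H_1(Z) = 0$. So, without changing $c$ in $B_2$, we may assume that $c$ is a mod $n$ cycle in $B_5$.

If $k = 3$, then $c$ is a $1$-cycle and bounds in $B_{25}$, so $z \cdot c \equiv 0$. If $k = 2$, lift $c$ to an integral chain with $\partial c = n\gamma$, and write $\gamma = \partial\Phi$ in $B_{25}$. Then $c - n\Phi$ is an integral $2$-cycle, and
$$
z \cdot c \equiv z \cdot (c - n\Phi) = 0 \pmod n,
$$
because $e(B_{25}) = 0$. Both cases are contradictory. Hence $H_k(B_1) \to H_k(B_4)$ is zero.

\smallskip
{\it Conclusion.} By scaling, for each fixed $j$ and large $i$, the inclusion $B_{5^j} \subset B_{5^{j+1}}$ is trivial on $\pi_1$, $H_2$ and $H_3$. By the eventual Hurewicz theorem \cite[\S 0.8]{DV}, a composition of a fixed number of such inclusions factors through a $3$-connected complex. The open $4$-manifold $B_1$ has the homotopy type of a $3$-complex, so this composition is null-homotopic.
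\end{proof}

\begin{proof}[Proof of Proposition \ref{MainProp}]
Suppose that the conclusion fails. Then there are a subsequence, again indexed by $i$, points $y_i$ with $d(x_i,y_i) \to 0$, and numbers $C_i \to \infty$ and $r_i$ with $C_ir_i \to 0$, such that $B(y_i,r_i)$ is not contractible in $B(y_i,C_ir_i)$.

After passing to a further subsequence, choose $s_i \in [r_i, \sqrt{C_i}\,r_i]$ such that $(M_i,y_i)$ rescaled by $s_i^{-1}$ is conical, with limit $C(Z')$. Next choose $\sigma_i \to 0$ among the scales which define the tangent cone $C(Z)$ in hypothesis (1). If $\sigma_i$ tends to zero slowly enough, then $s_i/\sigma_i \to 0$, and $(M_i,y_i)$ rescaled by $\sigma_i^{-1}$ is conical with limit $C(Z)$. By hypothesis (2), in both rescalings every ball of fixed radius about $y_i$ eventually has $e = 0$.

Lemma \ref{Link} gives $H_1(Z') = 0$. By Lemma \ref{Contract}, $B(y_i,s_i)$ is contractible in $B(y_i,R_0s_i)$ for large $i$. Since $r_i \leq s_i$ and $R_0s_i \leq C_ir_i$ for large $i$, this is a contradiction.
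\end{proof}

\begin{rmk}
(1) Hypothesis (1) of Proposition \ref{MainProp} cannot be omitted. The Eguchi--Hanson space has a free isometric involution whose quotient is homotopy equivalent to $\R P^2$. Its blow-downs have $e = 0$, but are not uniformly locally contractible. The examples in \cite{Me} show that hypothesis (2) cannot be omitted either.

(2) Let $X$ be a limit of manifolds as in Theorem \ref{Main1}. Our proof shows that, outside a finite set, $X$ is an ANR homology manifold whose product with $\R^2$ is a manifold. We do not prove that this part of $X$ is itself a manifold. Theorem \ref{GPWthm} is purely topological, so our argument also leaves open whether Theorem \ref{Main1} holds for diffeomorphism types.
\end{rmk}

\end{document}
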